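# Smooth extension of biholomorphisms to Levi degenerate boundaries

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a biholomorphism between bounded domains of $\mathbb C^N$ whose boundaries contain $C^\infty$ pseudoconvex hypersurfaces $M$, $M'$ of the same constant Levi rank. We prove that, if $M$ and $M'$ are 2-nondegenerate, $f$ extends as a $C^\infty$ diffeomorphism near every point of $M$ whose cluster set lies in $M'$. No boundary regularity of $f$ is assumed. For an arbitrary order of nondegeneracy, the same holds as soon as $f$ has a limit at the point. This is Fefferman's mapping theorem for boundaries foliated by complex manifolds.

## 1. Introduction

Let $\Omega\subset\mathbb C^N$ be a bounded domain. A *face of rank $s$* is a relatively open set $M\subset\partial\Omega$ which is a $C^\infty$ hypersurface with $\Omega$ on one side, is pseudoconvex from that side, and has a Levi form of constant rank $s\ge1$. We always assume $m=N-1-s\geq 1$, so that $M$ is foliated by complex $m$-manifolds.

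The simplest example is the face $S^3\times\mathbb D$ of $\mathbb B^2\times\mathbb D$. Along it biholomorphisms can be very irregular, as shown by
$$(w,\zeta)\longmapsto(w,\zeta+\chi(w)),\qquad \chi\in H^\infty(\mathbb B^2),\quad |\chi|<1/4. \tag{1.1}$$
Near $\zeta=0$ both the domain and its image are bounded by $S^3\times\mathbb C$. Richer examples are the smooth part of the boundary of the Lie ball, which is locally the tube over the future light cone, and more generally tubes over smooth cones with strongly convex section. These are *2-nondegenerate* (see §2.1).

The local equivalence problem for 2-nondegenerate hypersurfaces was solved in dimension five by Isaev and Zaitsev [IZ] and by Medori and Spiro [MS]. Large classes in higher dimension are treated in [PZ, SZ]. The resulting invariants give information on the domain only if biholomorphisms are smooth up to the boundary. For strictly pseudoconvex boundaries this is Fefferman's theorem [Fe]. Its local versions rely on peak functions or on subelliptic estimates [FR, Be], and neither exists along a face.

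We recall that the *cluster set* of $f$ at $p$ consists of all limits of $f(b_j)$ with $b_j\to p$. Our main result is the following.

**Theorem 1.1.** *Let $f:\Omega\to\Omega'$ be a biholomorphism of bounded domains, and let $M\subset\partial\Omega$, $M'\subset\partial\Omega'$ be 2-nondegenerate faces of the same rank. If the cluster set of $f$ at $p\in M$ is contained in $M'$, then $f$ extends to a $C^\infty$ diffeomorphism from a neighbourhood of $p$ in $\overline\Omega$ onto an open subset of $\overline{\Omega'}$.*

Nothing is assumed on the rest of the two boundaries. A priori the cluster set may be large and may carry holonomy of the foliation. The last step of the proof works for every order of nondegeneracy.

**Theorem 1.2.** *Let $f:\Omega\to\Omega'$ be a biholomorphism of bounded domains, and let $M$, $M'$ be faces of the same rank. Assume that $f$ has a limit $p'\in M'$ at $p\in M$, and that $M'$ is finitely nondegenerate at $p'$. Then the conclusion of Theorem 1.1 holds.*

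By (1.1), both theorems fail without nondegeneracy. We do not know whether the limit in Theorem 1.2 exists automatically when the order is at least three.

The closest earlier results start from a differentiable map. By theorems of Lamel [La] and of Berhanu and Xiao [BX], the boundary map between $k$-nondegenerate hypersurfaces is smooth if it is a CR diffeomorphism of class $C^k$. Finitely differentiable maps into Levi degenerate targets are studied in [KLX, GL]. Smoothness of continuous or Hölder maps was obtained in the strictly pseudoconvex case in [PK, PT, Tu].

The proof uses several classical ideas: Pinchuk's scaling [Pi], Webster's lift to the bundle of hyperplanes [We], asymptotically holomorphic reflection [PK, Fo], and the squared distance from a totally real manifold [Ch]. The models that arise are Siegel domains of the third kind; their boundaries are studied in [GKS]. The metric of §3.1 is of the type estimated by Fu [Fu], and the contact geometry of the leaf space is used as in [SZ]. The main new point is that scaling limits of $f$ are rigid. They preserve a field of quadrics, this makes them rational in the normal variable, and a minimum argument then makes them affine in that variable.

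The paper is organised as follows. In §2 we describe faces and their models, and in §3 we construct the scaling limits. Theorem 1.2 is proved in §4. Rigidity is established in §5, and §6 contains the proof of Theorem 1.1.

*Notation.* $\mathbb H$ is the upper half-plane and $\mathbb H_s$ is the Siegel upper half-space. We write $A\lesssim B$ for $A\le CB$, and $A\approx B$ when this holds in both directions. Objects attached to $\Omega'$ carry a prime.

## 2. Preliminaries

### 2.1. The Levi foliation

Let $M$ be a face, with complex tangent distribution $\mathcal D$ and Levi kernel $\mathcal K$. Locally there are linear coordinates $(w,\zeta)\in\mathbb C^{s+1}\times\mathbb C^m$ in which the leaves of $\mathcal K$ are graphs
$$w=\Psi(n,\zeta),\qquad n\in\mathbb R^{2s+1},$$
with $\Psi$ smooth and holomorphic in $\zeta$ [Fr].

Since $\mathcal K$ is the Cauchy characteristic distribution of $\mathcal D$, the latter descends to a contact structure on the space of leaves. We choose *Darboux coordinates* $n=(t,x,y)$, with contact form $\vartheta=dt-2y\cdot dx$. We also choose a defining function $\rho_0$, negative on $\Omega$, such that $\eta=-2i\partial\rho_0$ restricts to $\vartheta$ on $M$. Then
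$$\eta_w\Psi_n=\vartheta,\qquad \eta_w\Psi_\zeta+\eta_\zeta=0. \tag{2.1}$$
As $\Psi_n$ has rank $s+1$, these equations show that $\eta$ is holomorphic in $\zeta$.

Darboux coordinates can be centred at any leaf by a Heisenberg translation, and can be continued along a leaf by holonomy. We give $x,y$ weight 1 and $t$ weight 2. The symbol $O_k$ denotes a smooth function whose Taylor series in $n$ has only terms of weight at least $k$, for every $\zeta$.

Let $\bar L_1,\dots,\bar L_{N-1}$ span $\mathcal D^{01}$. The face is *finitely nondegenerate at $p$* if the covectors $(\bar L^\alpha\eta)(p)$ span $(\mathbb C^N)^*$. It is *2-nondegenerate* if, at every point, those with $|\alpha|\le2$ already span [BER].

Let $I_p$ be the ideal of formal series on $M$ generated by the holomorphic coordinates centred at $p$. A smooth function $a$ satisfies $\bar L^\alpha a(p)=0$ for all $|\alpha|\le k$ exactly when it vanishes to order $k+1$ modulo $I_p$.

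### 2.2. The Siegel models

Let $B$ be an $m$-dimensional Hermitian manifold, $Z:B\to\mathbb H_s$ a holomorphic map and $Y=\operatorname{Im}Z$. We set
$$\mathcal S(Z)=\{W=(u,z,\zeta)\in\mathbb C\times\mathbb C^s\times B:\ r>0\},\qquad r=\operatorname{Im}u-(\operatorname{Im}z)^TY^{-1}\operatorname{Im}z.$$
For $y\in\mathbb C^s$ put
$$S_y=u-2y\cdot z+y^TZy,\qquad \xi_y=dS_y.$$
Then $r=\min_{y\in\mathbb R^s}\operatorname{Im}S_y$, and the minimum is attained at $y(W)=Y^{-1}\operatorname{Im}z$. In particular $r$ is plurisuperharmonic. We use the norm
$$\|X\|=\frac{|\xi_y(X)|}{r}+\frac{|Y^{-1/2}(dz-dZ\,y)(X)|}{\sqrt r}+|d\zeta(X)|,\qquad y=y(W). \tag{2.2}$$
A direct computation gives $\|X\|^2\approx\partial\bar\partial(-\log r)(X,\bar X)+|d\zeta(X)|^2$, with absolute constants.

### 2.3. Siegel charts

**Lemma 2.1.** *Let Darboux coordinates be centred at the leaf $\Lambda$ through $q\in M$. There are holomorphic coordinates $\chi_q=(u,z,\zeta)$ centred at $q$, with $\Lambda=\{u=z=0\}$, and a holomorphic map $Z:\Lambda\to\mathbb H_s$, such that on $M$*
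$$u=t+y^TZy+O_3,\qquad z=x+Zy+O_2,$$
$$\eta=(1+O_1)\,du-(2y+O_2)\cdot dz+(y^T\partial_\zeta Z\,y+O_3)\cdot d\zeta. \tag{2.3}$$
*They depend smoothly on $q$, on a neighbourhood of locally uniform size. Moreover:*

(a) *Two such charts for the same Darboux coordinates have the same $Z$. Their functions $u$, respectively $z$, differ by terms of weight at least 3, respectively 2, in $(u,z)$.*

(b) *$M$ is 2-nondegenerate along $\Lambda$ if and only if $Z$ is an immersion.*

(c) *There is a holomorphic function $\varphi=u+O(|z|^2+|u|^2)$ such that $\operatorname{Im}\varphi\gtrsim|z|^2+\operatorname{dist}(\cdot,M)$ on $\Omega$ near $q$.*

*Proof.* Put $u_0=\eta_w(0,\zeta)\cdot(w-\Psi(0,\zeta))$. By (2.1), $du_0=\eta$ along $\Lambda$ and $u_0=t+O(|n|^2)$ on $M$. Complete $(u_0,\zeta)$ to a coordinate system by $s$ components $z_0$ of $w-\Psi(0,\zeta)$. On $M$ we have $z_0=A_1x+A_2y+O_2$, where the linear part identifies $\mathcal D/\mathcal K$ with $\mathbb C^s$.

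The plane $y=0$ is isotropic for $d\vartheta$ and the Levi form is definite on $\mathcal D/\mathcal K$. So this plane contains no complex line, and $A_1$ is invertible. Set $z=A_1^{-1}z_0$ and $Z=A_1^{-1}A_2$.

Subtract from $u_0$ the quadratic form in $z$ that cancels the terms quadratic in $x$. This gives $u=t+x^TCy+y^TEy+O_3$, with $E$ symmetric. Let $b_1$ be the part of weight one of the $dz$-coefficient of $\eta$. The terms of weight two in $\eta|_M=\vartheta$ give
$$Cy+b_1=-2y,\qquad C^Tx+2Ey+Z^Tb_1=0.$$
Hence $C=0$, $b_1=-2y$ and $Z=E$. The $d\zeta$-coefficient follows because $\eta$ annihilates the leaves. The domain is therefore given by
$$r+O(|\operatorname{Re}u|^2+|\operatorname{Re}u||z|+|z|^3)>0, \tag{2.4}$$
and pseudoconvexity gives $Y>0$.

(a) The equation $dx+Z\,dy=0$ describes $(\mathcal D/\mathcal K)^{01}$, so it determines $Z$. The difference of two functions $u$ is holomorphic and is $O_3$ on $M$. A lowest term of weight less than 3 would vanish on $\{r=0\}$, hence identically. The same argument applies to $z$.

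(b) Modulo $I_q$ we may use $(y,\bar\zeta)$ as coordinates, and then $t=O(|y|^2)$, $x=O(|y|)$. By (2.3), $\eta(X)$ vanishes to order three modulo $I_q$, for a constant vector $X$, exactly when $du(X)=dz(X)=dZ(X)=0$.

(c) Put $\tilde u=u+\frac i2z^TY(q)^{-1}z$. By (2.4), on a small neighbourhood of $q$ in $\Omega$,
$$\operatorname{Im}\tilde u\ge c\big(|z|^2+\operatorname{dist}(\cdot,M)\big)-C(\operatorname{Re}\tilde u)^2.$$
Take $\varphi=\tilde u+iC'\tilde u^2$ with $C'$ large, and shrink the neighbourhood. ∎

We call $\chi_q$ a *Siegel chart* and $Z$ the *period map*. A change of Darboux coordinates changes $Z$ by an automorphism of $\mathbb H_s$. So the invariant metric $|Y^{-1/2}dZ\,Y^{-1/2}|$ induces a well-defined continuous seminorm on $\mathcal K$. On a compact subset of a 2-nondegenerate face, it is comparable with the Euclidean norm.

## 3. The blow-ups of a biholomorphism

### 3.1. Rescaling

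Let $o=(i,0,0)$, and put
$$\theta_{q,\delta}(u,z,\zeta)=\chi_q^{-1}(\delta u,\sqrt\delta z,\zeta),\qquad b(q,\delta)=\theta_{q,\delta}(o).$$
The points $b(q,\delta)$ parametrize a local collar of $M$ in $\Omega$, with $\delta\approx\operatorname{dist}(b,M)$. Let $\rho=\kappa\rho_0$ be any defining function. By (2.4), as $\delta\to0$,
$$-\delta^{-1}\rho\circ\theta_{q,\delta}\longrightarrow\kappa(0,0,\zeta)\,r \tag{3.1}$$
in $C^\infty$ on compact sets, locally uniformly in $q$.

Consequently, for large $A$, the form
$$|X|_b^2=\partial\bar\partial(-\log(-\rho))(X,\bar X)+A|X|^2$$
is a metric on $\Omega$ near a given compact subset of $M$. Its rescalings converge to metrics uniformly comparable with (2.2).

**Lemma 3.1.** *Let $q_j$ converge in $M$ and $\delta_j\to0$. Let $\psi_j$ be holomorphic maps of a connected manifold into the part of $\Omega$ where Lemma 2.1(c) holds for $\chi_{q_j}$. If $\theta_{q_j,\delta_j}^{-1}\circ\psi_j$ is bounded at one point, it is locally bounded.*

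*Proof.* The functions $\delta_j^{-1}\varphi_j\circ\psi_j$ have positive imaginary part and are bounded at one point, so they are locally bounded. Lemma 2.1(c) then bounds $z/\sqrt{\delta_j}$ and $u/\delta_j$. ∎

### 3.2. The limit maps

From now on $f$ is a biholomorphism, $M$ and $M'$ have the same rank, and the cluster set at $p$ lies in $M'$. There are then a neighbourhood $\mathcal U$ of $p$ and a compact set $K\subset M'$ containing all cluster values at points of $M\cap\mathcal U$. Fix a defining function $\rho'$ near $K$. After shrinking $\mathcal U$, the positive function
$$\ell=-\rho'\circ f$$
is defined on $\Omega\cap\mathcal U$.

Let $q_j\to q\in M\cap\mathcal U$, $\delta_j\to0$ and $\theta_j=\theta_{q_j,\delta_j}$. Let $\mathcal S$ be the model at $q$, over a small ball of its leaf that is relatively compact in $\mathcal U$. Along a subsequence, the bounded maps $f\circ\theta_j$ converge to a holomorphic map $\gamma:\mathcal S\to K$.

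The Levi form vanishes on the image of $d\gamma$, so $\gamma$ takes values in one leaf $\Lambda$. Let $B$ be the universal cover of $\Lambda$, with the metric induced from $\mathbb C^N$, and let $g:\mathcal S\to B$ be a lift of $\gamma$. Choose Darboux coordinates near $\gamma(o)$ and write $f(\theta_j(o))=b'(q_j',\delta_j')$. Continuing these coordinates along $\Lambda$, we obtain a period map $Z':B\to\mathbb H_s$. We put $\mathcal S'=\mathcal S(Z')$.

**Proposition 3.2.** *Along a subsequence, the maps $f\circ\theta_j$, rescaled in the target by $\delta'_j$, converge to a local biholomorphism $F=(u',z',g):\mathcal S\to\mathcal S'$ with $F(o)=(i,0,g(o))$. Moreover:*

(a) *$\|dF(X)\|\approx\|X\|$ uniformly on $\mathcal S$;*

(b) *$\ell\circ\theta_j/\delta'_j$ converges to $\ell_F=(\kappa\circ g)\,(r'\circ F)$, where $\kappa>0$ is smooth on $B$ and $d\log\kappa$ is bounded over $K$.*

*Proof.* The continued Darboux coordinates provide, near each point of $B$ and for large $j$, Siegel charts centred at the leaf with parameter $n(q_j')$. We rescale all of them by $\delta_j'$. By Lemma 2.1(a), their transition maps converge to the identity in $(u,z)$.

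For $W\in\mathcal S$ and large $j$, the map $f\circ\theta_j$ sends a neighbourhood of $W$ into the chart attached to $g(W)$. By Lemma 3.1, the set of points near which the rescaled maps are bounded is open and closed, and it contains $o$. This gives $F$.

Since $f^{-1}$ is bounded, Lemma 3.1 also applies to the rescaled inverses near $F(o)$. Thus $dF(o)$ is invertible. By Hurwitz's theorem $dF$ is invertible everywhere, so $F$ is open and $r'\circ F>0$.

The invertibility of $dF(o)$, for all sequences, shows that $f$ is bi-Lipschitz for the metrics $|\cdot|_b$ near compact subsets of $M\cap\mathcal U$. Passing to the limit gives (a).

Claim (b) is (3.1). Along the leaves, $d\log\kappa$ does not depend on the Darboux coordinates. So it comes from a smooth form on $M'$, which is bounded on $K$. ∎

We call $F$ a *blow-up at $q$*. We write $\ell_F(iT)$ for $\ell_F(iT,0,0)$. Since $\ell_F>0$ for every blow-up, the ratio $\ell(b(q,\delta/2))/\ell(b(q,\delta))$ is locally bounded below. Hence
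$$\ell(b(q,\delta))\gtrsim\delta^C. \tag{3.2}$$

**Lemma 3.3.** *Suppose that, for every blow-up $F$ at $q$, the function $\ell_F(iT)$ tends to zero either as $T\to0$ or as $T\to\infty$. Then the second possibility never occurs.*

*Proof.* Assume that it occurs along $(q_j,\delta_j)$. Fix a small $\delta_*>0$, and let $\tilde\delta_j$ minimize $\delta\mapsto\ell(b(q_j,\delta))$ on $[\delta_j,\delta_*]$. The minimum tends to zero, so $\tilde\delta_j\to0$. Since $\ell_F(iT)\to0$ as $T\to\infty$, we also have $\tilde\delta_j/\delta_j\to\infty$.

A blow-up $\tilde F$ along $(q_j,\tilde\delta_j)$ then satisfies $\ell_{\tilde F}(iT)\ge\ell_{\tilde F}(i)>0$ for all $T>0$. This contradicts the hypothesis. ∎

## 4. From continuity at a point to smoothness

In this section $f$ has a limit $p'$ at $p$. All coordinates are centred at $p$ and $p'$.

### 4.1. The blow-ups at $p$

Let $\mathcal S_0$ and $\mathcal S_0'$ be the fibres of the models through $o$ and $F(o)$. In the coordinates $(\tilde u,z)$ of the proof of Lemma 2.1(c), each is the unbounded realization of the ball.

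**Lemma 4.1.** *Every blow-up at $p$ maps $\mathcal S_0$ onto $\mathcal S_0'$ by a map $(\tilde u,z)\mapsto(\tilde u,Az)$ with $A$ linear. In particular $\ell_F(iT)=T\ell_F(i)$, and $du\circ dF(o)^{-1}=du'+c\cdot d\zeta'$ for some $c\in\mathbb C^m$.*

*Proof.* We have $\theta_j\to p$ on $\mathcal S_0$. Hence $\gamma\equiv p'$ there, and $F(\mathcal S_0)$ is an open subset of $\mathcal S'_0$.

A limit of the bounded maps $f^{-1}\circ\theta_j'$ equals $p$ on an open subset of $\mathcal S_0'$, hence on all of $\mathcal S_0'$. By Lemma 3.1, the rescaled inverses converge near $\mathcal S'_0$. So $F:\mathcal S_0\to\mathcal S_0'$ is a biholomorphism of balls preserving the base points.

If $F$ fixes $\infty$, it has the stated form, and $\ell_F(iT)\to0$ as $T\to0$. Otherwise $\ell_F(iT)\to0$ as $T\to\infty$, which Lemma 3.3 excludes. ∎

It follows that $\ell(b(q,\delta/2))\le\frac34\ell(b(q,\delta))$ for $(q,\delta)$ near $(p,0)$. So, for some $\varepsilon>0$,
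$$\ell(b(q,\delta))\lesssim\delta^{2\varepsilon}. \tag{4.1}$$

### 4.2. The transversal part of the boundary map

By Fatou's theorem, $f$ has nontangential limits almost everywhere on $M$. Near $p$ we write them as
$$f^*=(\Psi'(h,k),k),\qquad h\in\mathbb R^{2s+1},\quad k\in\mathbb C^m.$$

We use almost analytic extensions of smooth maps, that is, extensions whose $\bar\partial$ vanishes to infinite order on the real space. We also use the following standard fact [BCH, Ch. V].

> Let $H$ be a bounded $C^1$ function on a wedge $\{q+i\beta:\ \beta\in\Gamma,\ |\beta|\text{ small}\}$, where $\Gamma$ is an open convex cone. If $\bar\partial H=O(|\beta|^j)$ for all $j$, then $H$ has a distributional boundary value, whose wave front set lies in the dual cone of $\Gamma$.

The wave front set of a real distribution is symmetric. Hence a real boundary value of this kind is smooth.

**Lemma 4.2.** *Near $p$, the map $h$ agrees almost everywhere with a $C^\infty$ map.*

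*Proof.* Let $\Theta(n,\zeta)=(q,[\eta(q)])$ be the lift of $M$ to the bundle of complex hyperplanes. Let $\tilde f$ be the holomorphic map induced by $f$ on this bundle.

By (2.3), the complex derivatives $\partial_n\Theta'$, $\partial_\zeta\Theta'$ are linearly independent. Extend $\Theta'$ almost analytically in $n$, keeping it holomorphic in $\zeta$, and add $m$ complementary complex variables. This gives a local diffeomorphism onto a neighbourhood of the lift of $p'$. Let $\Phi$ be the $n$-component of its inverse. Then $\Phi\circ\Theta'=n$, and $\bar\partial\Phi$ vanishes to infinite order on $\Theta'(M')$.

In the source, identify $q$ with $(n,\zeta)\in\mathbb R^{2N-1}$ and extend $\Theta$ almost analytically in all these variables. Let $\beta$ lie in a narrow cone around $\partial_t$, and put $\delta=\vartheta_q(\beta)\approx|\beta|$. By (2.3), in the chart $\chi_q$ the element $\Theta(q+i\beta)$ consists of the point
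$$(i\delta+O(\delta^2),\,O(\delta),\,O(\delta))$$
and the hyperplane
$$[\,du+O(\delta)\,dz+O(\delta^2)\,d\zeta\,].$$
After rescaling by $\delta$, it tends to $(o,[du])$.

By Lemma 4.1, along any sequence with $q\to p$ and $\beta\to0$, the rescaled images accumulate only at elements $(o,[du'+c\cdot d\zeta'])$. Undoing the rescaling and using (4.1), we get
$$\operatorname{dist}\big(\tilde f(\Theta(q+i\beta)),\Theta'(M')\big)\lesssim|\beta|^\varepsilon$$
for $q$ near $p$ and $\beta$ small. The same convergence, together with (3.2), bounds $d\tilde f$ at these points by a power of $|\beta|^{-1}$.

Hence $H=\Phi\circ\tilde f\circ\Theta$ is bounded, $\bar\partial H=O(|\beta|^j)$ for all $j$, and $\operatorname{Im}H\to0$. Its boundary value is therefore smooth. By dominated convergence it equals $h$ almost everywhere. ∎

### 4.3. The leafwise part of the boundary map

Put $A(q,\zeta')=\Psi'(h(q),\zeta')$. This function is smooth in $q$ and holomorphic in $\zeta'$.

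Both $k$ and $A(q,k(q))$ are bounded almost everywhere limits of smooth CR functions, namely components of translates of $f$. For any smooth $a(q,\zeta')$ holomorphic in $\zeta'$, the chain rule and passage to the limit give
$$\bar L[a(q,k(q))]=(\bar La)(q,k(q))$$
in the sense of distributions. By induction,
$$(\bar L^\alpha A)(q,k(q))=0\quad\text{almost everywhere, for all }|\alpha|\ge1. \tag{4.2}$$
Since $k(q)\to0$ as $q\to p$, these functions also vanish at $(p,0)$. For $|\alpha|=1$, equations (4.2) and (2.1) give $\vartheta'(dh(\bar L))=0$. Thus $h^*\vartheta'=\lambda\vartheta$ for a smooth function $\lambda$.

**Lemma 4.3.** $\lambda(p)\ne0$.

*Proof.* Let $\varphi'$ be the function of Lemma 2.1(c) at $p'$. On $M'$ it equals $t+O(|n|^2)$. If $\lambda(p)=0$, then $\varphi'\circ f^*=O(|q-p|^2)$.

Take a small smoothly bounded subdomain of $\Omega$ whose boundary agrees with $M$ near $p$. At the point of the inner normal at distance $\delta$ from $p$, its Poisson kernel is $O(\delta(\delta+|q-p|)^{-2N})$. As $\log|\varphi'\circ f|$ is subharmonic and bounded above, we obtain $|\varphi'\circ f|\lesssim\delta^2$ at that point. But $\operatorname{Im}\varphi'\circ f$ is positive and harmonic, so it is $\gtrsim\delta$ by Hopf's lemma. ∎

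*Proof of Theorem 1.2.* Let $I_0\subset\mathbb C[[n]]$ be the ideal generated by $\Psi'(n,0)$. It defines a smooth formal manifold of dimension $s$, and $I_{p'}=(I_0,\zeta')$.

By (4.2), $\Psi'(h,0)\in I_p$. So $h$ maps the formal manifold defined by $I_p$ into the one defined by $I_0$. On $\mathcal D_p$ we have $h^*d\vartheta'=\lambda(p)\,d\vartheta$, which has rank $2s$. Hence $dh(\mathcal D_p^{01})$ has dimension $s$, and this formal map is a submersion. Consequently,
$$\phi\circ h\in I_p\quad\Longrightarrow\quad\phi\in I_0. \tag{4.3}$$

We claim that the differentials $\partial_{\zeta'}\bar L^\alpha A(p,0)$, $|\alpha|\geq1$, have no common kernel. Suppose that $v\ne0$ lies in all their kernels. By (4.3),
$$\partial_v\Psi'(n,0)-\partial_v\Psi'(0,0)\in I_0.$$
Consider the constant vector $X=(\partial_v\Psi'(0,0),v)\neq0$. By (2.1),
$$\eta'(X)=\eta'_w\cdot\big(\partial_v\Psi'(0,0)-\partial_v\Psi'(n,\zeta')\big)\in I_{p'}.$$
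This contradicts finite nondegeneracy at $p'$, and proves the claim.

The implicit function theorem now applies to $m$ of the equations (4.2). It shows that $k$ is smooth near $p$. Thus $f^*$ is smooth, and $f$ is smooth up to $M$ by boundary regularity for bounded harmonic functions.

Finally, Lemma 4.3 gives $\ell\approx\delta$ near $p$. By Proposition 3.2, $|\det df|\approx(\ell/\delta)^{(s+2)/2}$. So $df(p)$ is invertible. ∎

## 5. Rigidity of the blow-ups

We now assume the hypotheses of Theorem 1.1, so that $Z$ and $Z'$ are immersions. Let $F$ be a blow-up at any point of $M\cap\mathcal U$. We put $R=r'\circ F$ and $e=(1,0,0)$.

### 5.1. The field of quadrics

For a covector $\xi=\xi_u\,du+\xi_z\cdot dz+\xi_\zeta$ on a model, define
$$Q(\xi)=\xi_u\,\xi_\zeta-\tfrac14\,\xi_z^T\,dZ\,\xi_z\ \in T^*B.$$
The manifold $\mathcal H=\{\xi_u\ne0,\ Q(\xi)=0\}$ consists of the nonzero multiples of the covectors $\xi_y$, $y\in\mathbb C^s$. Since $Z$ is an immersion, the $\xi_y$ span the cotangent space at each point.

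If $\xi=a\xi_y+b\cdot(dz-dZ\,y)+c$ with $c\in T^*B$, then $Q(\xi)=ac-\frac14b^TdZ\,b$. Let $\|\cdot\|_*$ be the norm dual to (2.2). Over $K$ we therefore have
$$|Q'(\xi)|\lesssim\|\xi\|_*^2/r'. \tag{5.1}$$

**Lemma 5.1.** *$Q'(\xi_y\circ dF^{-1})=0$ on $\mathcal S$, for all $y\in\mathbb C^s$.*

*Proof.* Let $r(W_0)=0$ and $y=y(W_0)$. On the half-plane $W_0+\tau e$, $\tau\in\mathbb H$, we have $r=\operatorname{Im}\tau$ and $\|\xi_y\|_*\approx\operatorname{Im}\tau$. By (5.1) and Proposition 3.2(a), the holomorphic section $\sigma(\tau)=Q'(\xi_y\circ dF^{-1})$ of $g^*T^*B$ satisfies
$$|\sigma|\lesssim(\operatorname{Im}\tau)^2/R.$$
The function $R$ is positive and superharmonic, so $R\gtrsim\operatorname{Im}\tau$ for bounded $\tau$. Hence $\sigma\to0$ locally uniformly at the real axis.

The leaves have bounded curvature over $K$, and $\partial\bar\partial|\gamma|^2=|d\gamma|^2$. Thus $\log|\sigma|+C|\gamma|^2$ is subharmonic for large $C$. It tends to $-\infty$ along the real axis, so $\sigma\equiv0$.

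This proves the identity at every $W$ for $y=y(W)$. The expression is holomorphic in $W$ and polynomial in $y$, and $\partial y(W)/\partial\bar z$ is invertible. Repeated differentiation in $\bar z$ shows that all its $y$-derivatives vanish at $y(W)$. ∎

### 5.2. Rationality in the normal variable

Consider on $\mathcal S'$ the vector fields
$$\partial_{u'},\qquad\partial_{z'_i},\qquad 2z_i'\,\partial_{u'}+\sum_jZ'_{ij}\,\partial_{z_j'},\qquad 2u'\partial_{u'}+z'\cdot\partial_{z'}. \tag{5.2}$$
Their flows permute the functions $S'_y$ up to constant factors and additive constants. So they preserve $\mathcal H'$.

**Lemma 5.2.** *The pull-backs by $F$ of the fields (5.2) are polynomial in $u$. The maps $u'$, $z'$ and $Z'\circ g$ are rational in $u$.*

*Proof.* Let $V$ be one of the pull-backs. Since the $\xi_y$ span, we can choose $(W,y)$ with $\xi_y(F^*\partial_{u'})\ne0$. Near this covector, Lemma 5.1 shows that $F$ carries $\mathcal H$ into $\mathcal H'$. The dimensions agree, so the image is open. Hence the flow of $V$ takes $S_y$ to solutions of $Q(dS)=0$.

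Differentiating along the flow, we see that $P=\xi_y(V)$ satisfies
$$\partial_\zeta P+(y^T\partial_\zeta Z\,y)\,\partial_uP+(\partial_\zeta Z\,y)\cdot\partial_zP=0.$$
Therefore, for a holomorphic germ $\pi(t,x,y)$,
$$P(W,y)=\pi\big(u-y^TZ(\zeta)y,\ z-Z(\zeta)y,\ y\big). \tag{5.3}$$
Differentiation in $y_i$ at fixed $W$ acts on $\pi$ as
$$E_i(\zeta)=\partial_{y_i}-\sum_jZ_{ij}(\zeta)(\partial_{x_j}+2y_j\partial_t).$$
Put $a=v\cdot E(\zeta)$ and $b=v\cdot E(\tilde\zeta)$, with $v\in\mathbb C^s$ and $\zeta,\tilde\zeta$ near the base point. Since $P$ has degree at most two in $y$,
$$a^3\pi=b^3\pi=0.$$
Moreover,
$$[a,b]=2\,v^T\big(Z(\zeta)-Z(\tilde\zeta)\big)v\;\partial_t. \tag{5.4}$$
As $Z$ is not constant, we can make this coefficient nonzero.

Now expand $a^5b^3\pi$, $a^4b^3\pi$ and $a^3b^3\pi$, moving the factors $a$ to the right. Since $\partial_t$ commutes with $a$ and $b$, we obtain successively
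$$\partial_t^3a^2\pi=0,\qquad\partial_t^4a\pi=0,\qquad\partial_t^5\pi=0.$$
Thus $\partial_u^5P=0$ locally, hence everywhere. Since the $\xi_y$ span and do not depend on $u$, we get $\partial_u^5V=0$.

The last two kinds of fields in (5.2) are combinations of the independent fields $\partial_{u'}$, $\partial_{z_i'}$, with coefficients $u'$, $z'$, $Z'$ up to constants. Cramer's rule applied to the pull-backs gives the second claim. ∎

### 5.3. The behaviour at infinity

**Lemma 5.3.** *One of the following holds:*

(i) *$\ell_F(iT)\to0$ as $T\to\infty$;*

(ii) *$F^*\partial_{u'}$ is a constant multiple of $\partial_u$ along $\mathbb He$, and $\ell_F(iT)\to0$ as $T\to0$.*

*Proof.* We restrict all maps to $\mathbb He$, with coordinate $\tau$. The map $\Pi=Z'\circ g:\mathbb H\to\mathbb H_s$ is rational. We first show that $\Pi(\infty)\in\mathbb H_s$.

The Cayley transform of $\Pi$ is a rational matrix of norm less than one on $\mathbb H$, so it is holomorphic at $\infty$. Suppose that its norm at $\infty$ is one. Then some matrix coefficient $\phi$, taken between unit vectors, has $|\phi|<1$ on $\mathbb H$ and $|\phi(\infty)|=1$. Necessarily
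$$\phi=\phi(\infty)\big(1-i\mu/\tau+O(\tau^{-2})\big),\qquad\mu>0.$$
Thus $|\partial_\tau\phi|/(1-|\phi|^2)\gtrsim1/\operatorname{Im}\tau$ for large $\operatorname{Im}\tau$.

By the Schwarz lemma the same lower bound holds for the invariant norm of $\partial_\tau\Pi$, and so for $|\partial_\tau\gamma|$. The hyperbolic Laplacian of $|\gamma|^2$ is then bounded below by a positive constant on hyperbolic discs of arbitrarily large radius. By Green's formula, this contradicts the boundedness of $\gamma$.

So $\Pi(\infty)\in\mathbb H_s$. Since $M'$ is 2-nondegenerate and $K$ is compact, it follows that $|\partial_\tau\gamma|=O(|\tau|^{-2})$. By Proposition 3.2(b), $\ell_F(iT)\approx R(iT)$ for $T\ge1$.

The rational function $u'$ has positive imaginary part, so $u'=a\tau+O(1)$ with $a\ge0$. From $R>0$ we get $|\operatorname{Im}z'|=O(|\tau|^{1/2})$. Hence $z'$ has no pole at $\infty$.

Suppose that $a=0$. Then $u'$, $z'$ and $\Pi$ are all holomorphic at $\infty$. If $R(\infty)>0$, we would have $\|dF(\partial_u)\|=O(T^{-2})$ at $iT$, whereas Proposition 3.2(a) gives $\|dF(\partial_u)\|\approx T^{-1}$. So (i) holds.

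Suppose that $a>0$, so that $R(iT)\sim aT$. The components $(V_u,V_z,V_\zeta)$ of $F^*\partial_{u'}$ are polynomials in $\tau$. By Proposition 3.2(a), at $\tau=iT$,
$$\frac{|V_u|}{T}+\frac{|V_z|}{\sqrt T}+|V_\zeta|\approx\frac1{R(iT)}.$$
Letting $T\to\infty$, we find that $V_z=V_\zeta=0$ and that $V_u$ is constant. Then $g$ is constant on $\mathbb He$ and $R(iT)\approx T$ for all $T>0$. This is (ii). ∎

**Proposition 5.4.** *Every blow-up satisfies*
$$F(u,z,\zeta)=F(0,z,\zeta)+ue,\qquad r'\circ F=r.$$
*In particular, it extends holomorphically across $\{r=0\}$.*

*Proof.* By Lemma 3.3, alternative (ii) of Lemma 5.3 holds for all blow-ups at all points of $M\cap\mathcal U$.

Let $\nu$, $\nu'$ be smooth $(1,0)$-fields transversal to the complex tangent spaces of $M$, $M'$. Their rescaled directions converge to those of $\partial_u$, $\partial_{u'}$. By (ii) at the point $o$, the angle between the complex lines spanned by $df(\nu)$ and $\nu'$, in the metric $|\cdot|_{f(b)}$, tends to zero as $b$ tends to any point of $M\cap\mathcal U$.

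Apply this to the points $\theta_j(W)$. We obtain $F^*\partial_{u'}=U\partial_u$ on all of $\mathcal S$, for a holomorphic function $U$ without zeros.

For this field the function $P=U$ in (5.3) does not depend on $y$. Hence $E_i(\zeta)\pi=0$ for all $i$ and $\zeta$, and (5.4) gives $\partial_t\pi=0$. Thus $U$, $z'$ and $g$ do not depend on $u$, and $u'$ is affine in $u$ with slope $1/U$.

Since $R>0$ for all values of $\operatorname{Re}u$, the function $U$ is real and positive, hence constant. So $UR-r$ does not depend on $u$. Proposition 3.2(a) gives $R\approx r$, which forces $UR=r$. Evaluation at $o$ gives $U=1$. ∎

## 6. The extension theorem and the equivalence problem for domains

Let $J$ be the complex manifold of 2-jets of complex hypersurfaces of $\mathbb C^N$. The map $f$ induces a holomorphic map $f^{(2)}$ between the parts of $J$ over $\Omega$ and $\Omega'$.

To $q\in M$ we attach the 2-jet $\jmath(q)$ of the zero set of the Levi polynomial at $q$. It does not depend on the defining function or on the holomorphic coordinates.

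In a Siegel chart, write a hypersurface as a graph $u=\phi(z,\zeta)$. Under rescaling, the jet coordinates
$$u,\ z,\ \zeta,\ \phi_z,\ \phi_\zeta,\ \phi_{zz},\ \phi_{z\zeta},\ \phi_{\zeta\zeta}$$
have weights $2,1,0,1,2,0,1,2$. What matters is that all of them lie between 0 and 2.

**Lemma 6.1.** *If $M'$ is 2-nondegenerate, then $\jmath'(M')$ is totally real in $J$.*

*Proof.* We must show that the differentials of the jet coordinates have no common kernel on $TM'\otimes\mathbb C$. We work at the centre of a Siegel chart. By (2.3), a vector annihilated by the differentials of $u$, $z$, $\zeta$, $\phi_z$ is a combination of the $\partial_{\bar\zeta_a}$. By (2.4), $\phi_{zz}=2(Z'-\overline{Z'})^{-1}$ along the central leaf. Since $Z'$ is an immersion, $d\phi_{zz}$ is injective on such combinations. ∎

*Proof of Theorem 1.1.* For fixed $(x,y,\zeta)$, extend the curve $t\mapsto\jmath(t,x,y,\zeta)$ almost analytically to a map $c(\tau)$, smoothly in the parameters. Its projections $b(\tau)\in\mathbb C^N$, for $\operatorname{Im}\tau\ge0$, give a chart of $\overline\Omega$ near $p$. Put $\Gamma=f^{(2)}\circ c$ and $\delta=\operatorname{Im}\tau$. We claim that
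$$\operatorname{dist}\big(\Gamma(\tau),\jmath'(M')\big)\to0\quad\text{uniformly as }\delta\to0. \tag{6.1}$$

Let $t=\operatorname{Re}\tau$ and $q=b(t)$. In the jet coordinates of $\chi_q$,
$$c(\tau)=c(t)+i\delta\,\dot c(t)+O(\delta^2).$$
By (3.1), the rescaled real curve converges in $C^1$ to $t\mapsto\jmath_0+te$, where $\jmath_0$ is the jet attached to the origin of $\{r=0\}$. As the weights are at most two, the rescaled jet $c(\tau)$ converges to $\jmath_0+ie$.

By Proposition 5.4, a blow-up $F$ preserves the origin and the hypersurface $\{r=0\}$, and commutes with translations in $u$. Hence $F^{(2)}(\jmath_0+ie)=\jmath_0'+ie$. Since the weights are nonnegative, undoing the rescaling gives (6.1).

The same convergence, together with (3.2), bounds the first and second derivatives of $f^{(2)}$ at $c(\tau)$ by a power of $\delta^{-1}$. Therefore $\partial_{\bar\tau}\Gamma$ and $\partial_\tau\partial_{\bar\tau}\Gamma$ are $O(\delta^j)$ for every $j$, while $\partial_\tau\Gamma$ has at most polynomial growth.

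Let $\psi$ be the squared distance from $\jmath'(M')$ in a Hermitian metric of $J$. By Lemma 6.1, it is smooth and strictly plurisubharmonic near $\jmath'(K)$. So, on a small half-disc and for large $C$, the function $\omega=\psi\circ\Gamma+C\delta^2$ satisfies
$$\omega\ge0,\qquad\partial_\tau\partial_{\bar\tau}\,\omega\gtrsim|\partial_\tau\Gamma|^2.$$
It is bounded and, by (6.1), vanishes on the real axis. The maximum principle gives $\omega\lesssim\delta$ on a smaller half-disc. Testing the second inequality against a cut-off function, we obtain
$$\int_{|\tau'-\tau|<\delta/4}|\partial_\tau(f\circ b)|^2\lesssim\delta.$$

On this disc, the Cauchy–Green formula shows that $f\circ b$ differs from a holomorphic map by $O(\delta^j)$ in $C^1$, for every $j$. The mean value inequality yields
$$|d(f\circ b)(\tau)|\lesssim\delta^{-1/2},$$
uniformly in the parameters. Thus $f(b(t+i\delta))$ converges uniformly as $\delta\to0$, and $f$ extends continuously to $M$ near $p$. Its value at $p$ lies in $M'$, and Theorem 1.2 completes the proof. ∎

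**Corollary 6.2.** *Under the hypotheses of Theorem 1.1, the germs $(M,p)$ and $(M',f(p))$ are smoothly CR equivalent. For $N=3$, the map $f$ induces a local isomorphism of their canonical Cartan connections* [MS].

For instance, let $M$ be a 2-nondegenerate face of a bounded domain $\Omega\subset\mathbb C^3$. Suppose that $\Omega$ is biholomorphic to the Lie ball by a map whose cluster set at $p\in M$ misses the Shilov boundary. Then the Cartan curvature of $M$ vanishes near $p$.
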